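\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Explicit Regular Hypergraphs near the Gilbert--Varshamov Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $(d,k)$-regular Cayley hypergraphs on $\F_p^n$, for a fixed prime $p$ and any power $k$ of $p$, whose second eigenvalue in the sense of Feng and Li is at most $\eps$ times the first. The construction is deterministic and takes time polynomial in $n$ and $1/\eps$. Its degree is optimal up to a factor $\eps^{-o(1)}$, uniformly in $k$. As a consequence, we obtain explicit codes that approach the Gilbert--Varshamov bound over all these alphabet sizes, including codes with relative distance $1-\eps$, alphabet size $O(1/\eps)$ and rate $\eps^{1+o(1)}$. We also obtain hash functions and authentication codes with nearly optimal key length. The case $k=2$ gives a short proof of the theorem of Ta-Shma (2017) on small-bias sets.
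\end{abstract}

\maketitle

\section{Introduction}

Expander graphs are a basic tool in combinatorics and computer science, and the search for their hypergraph analogs goes back more than thirty years. For graphs, the theory has two sides. Random regular graphs have an almost optimal spectral gap \cite{Fri}, and are Ramanujan with positive probability \cite{HMY}. Graphs that are as good can also be constructed deterministically, from the arithmetic examples of \cite{LPS} to the recent algorithm for every degree in \cite{OAI}.

For hypergraphs there are several notions of spectrum. Friedman and Wigderson \cite{FW} used the adjacency tensor; see \cite{LP,ZZ} for recent sharp results on random hypergraphs. We follow Feng and Li \cite{FL}, who used an adjacency matrix. If every vertex has degree $d$ and every hyperedge has $k$ vertices, its largest eigenvalue is $d(k-1)$. Li and Sol\'e \cite{LS} call the hypergraph Ramanujan if the other eigenvalues lie within $2\sqrt{(d-1)(k-1)}$ of $k-2$. Dumitriu and Zhu \cite{DZ} showed that the second eigenvalue $\lambda$ controls expansion and mixing. Building on \cite{BDH}, they also proved that random regular hypergraphs are almost Ramanujan. A Ramanujan hypergraph satisfies $\lambda\le \eps d(k-1)$ as soon as $d$ is a large constant times
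\begin{equation}\label{eq:ram}
\Delta(k,\eps):=\frac1\eps+\frac1{k\eps^2}.
\end{equation}
Thus large hyperedges reduce the required degree from $\eps^{-2}$, its value for graphs, to as little as $\eps^{-1}$.

For fixed $d$ and $k$, almost Ramanujan hypergraphs can be found deterministically by the results of O'Donnell and Wu \cite{OW}. The problem is much harder when the hypergraph must be invariant under the translations of $\F_p^n$ and must be produced in time polynomial in $n$. We consider \emph{Cayley hypergraphs}, whose hyperedges are the cosets of $d$ subspaces of size $k$. They correspond to linear error-correcting codes over an alphabet of size $k$. With $N=p^n$ vertices, random subspaces give $\lambda\le\eps d(k-1)$ for $d=O(\Delta(k,\eps)\log N)$, by Bernstein's inequality and a union bound. For $k=2$ this is a case of the Alon--Roichman theorem \cite{AR}, and in general it is a form of the Gilbert--Varshamov bound. To match it explicitly is a long-standing problem.

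For $k=2$, these objects are the small-bias sets of Naor and Naor \cite{NN}. After a long line of work, including \cite{ABNNR,AGHP,BT}, Ta-Shma \cite{TS} reached $d=O(\eps^{-2-o(1)}\log N)$ using walks on a wide replacement product. See \cite{BD,CC,HMZ} for refinements and other constructions, and \cite{JM,JMRW} for other groups. For larger $k$, these results still give a degree of order $\eps^{-2-o(1)}\log N$, which misses the gain in \eqref{eq:ram}. At the other extreme, algebraic geometry codes \cite{TVZ} have the optimal degree once $k$ is at least a constant times $\eps^{-2}$. Between these extremes there was, as far as we know, a polynomial gap. For $k\approx1/\eps$ and large $N$, both approaches give a degree of about $\eps^{-2}\log N$, while random subspaces need only about $\eps^{-1}\log N$.

In this paper we close this gap in every fixed characteristic. More precisely, we prove the following.
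\begin{itemize}
\item For every power $k$ of a fixed prime, there are explicit Cayley hypergraphs with $\lambda\le\eps d(k-1)$ and
\[
d\le \Delta(k,\eps)\,\log_kN\cdot\exp\Big(O\big(\sqrt{\log(1/\eps)\log\log(1/\eps)}\big)\Big).
\]
The implied constant does not depend on $k$ (Theorem \ref{thm:main}). No Cayley hypergraph improves on $\Delta(k,\eps)\log_kN$ by more than a factor $O(\log(1/\eps))$ (Theorem \ref{thm:lower}).
\item For the same $k$, there are explicit $k$-ary codes with relative distance $1-1/k-\eps$ and rate $\min\{\eps,k\eps^2\}\,\eps^{o(1)}$ (Theorem \ref{thm:codes}).
\item There are explicit almost universal hash functions from $n$ bits to $h$ bits with a key of $\log_2n+h+o(h)$ bits (Theorem \ref{thm:mac}). They give strongly explicit cover-free hypergraphs of nearly optimal size (Theorem \ref{thm:cover}).
\end{itemize}

Our method is to use each random digit twice. We compute a sequence of fingerprints of a nonzero vector. Each one reads more of the random seed than the last, and is less likely to vanish. Every new part of the seed is also used to hash all the earlier fingerprints. Until a nonzero fingerprint appears, the error probability falls because of the first use. Afterwards it falls because of the second. The two rates are almost equal, so the time of the change does not matter.

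The paper is organized as follows. Section \ref{sec:prelim} contains the definitions and the standard results that we use. In Section \ref{sec:cayley} we compute the spectrum of a Cayley hypergraph and bound its degree from below. In Section \ref{sec:gap} we give the construction. Section \ref{sec:codes} contains the applications.

\section{Preliminaries}\label{sec:prelim}

Throughout, $p$ is a fixed prime, $\F=\F_p$, $N=p^n$ and $k=p^h$ with $h\ge1$. Constants, including those in running times, depend only on $p$. For $0<\eps\le1/4$ we write
\[
\Lambda(\eps)=\exp\Big(C\sqrt{\log(1/\eps)\log\log(1/\eps)}\Big)=\eps^{-o(1)},
\]
where the constant $C$ may change from one occurrence to the next. A \emph{digit} is an element of $\F$, and a \emph{seed} is a uniformly random string of digits.

\begin{definition}[regular hypergraph and adjacency matrix]
A hypergraph is \emph{$(d,k)$-regular} if each hyperedge has $k$ vertices and each vertex lies in $d$ hyperedges. We allow repeated hyperedges. Its \emph{adjacency matrix} $A$ has zero diagonal, and for $u\ne v$ the entry $A_{uv}$ counts the hyperedges containing $u$ and $v$. We denote its eigenvalues by $d(k-1)=\lambda_1\ge\dots\ge\lambda_N$, and put $\lambda=\max\{\lambda_2,|\lambda_N|\}$.
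\end{definition}

\begin{definition}[Cayley hypergraph]
Let $(U_s)_{s\in S}$ be a list of $d$ subspaces of $\F^n$, each of dimension $h$. The \emph{Cayley hypergraph} of this list has vertex set $\F^n$, and has one hyperedge for each $s$ and each coset of $U_s$. It is $(d,k)$-regular.
\end{definition}

\begin{definition}[uniform family]
A family $(L_s)_{s\in S}$ of linear maps $\F^n\to\F^h$ is \emph{$\eps$-uniform} if, for $s$ uniformly distributed in $S$,
\[
\Big|\PP(L_sx=y)-\frac1k\Big|\le\eps\qquad\text{for all } x\in\F^n\setminus\{0\},\ y\in\F^h.
\]
\end{definition}

We identify $\F^m$ linearly with the field $\F_{p^m}$, which can be constructed deterministically in time polynomial in $m$ \cite{Sho}. Apart from this, the construction uses only the following two classical results.

\begin{lemma}[Justesen \cite{Jus}]\label{lem:jus}
There is a constant $\delta>0$ such that for every $n$ there is a linear map $E:\F^n\to\F^{n'}$ with $n'=O(n)$, computable in polynomial time, for which $Ex$ has at least $\delta n'$ nonzero coordinates whenever $x\neq0$.
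\end{lemma}

\begin{lemma}[Gabber and Galil \cite{GG}; Theorem 8.2 in \cite{HLW}]\label{lem:gg}
For every $m\ge2$ there are eight explicit affine permutations of $(\mathbb Z/m\mathbb Z)^2$, consisting of four maps and their inverses, such that the sum of their permutation matrices has second largest eigenvalue at most $5\sqrt2<8$.
\end{lemma}

\section{Spectra and degrees of Cayley hypergraphs}\label{sec:cayley}

In this section we determine what a construction can hope to achieve. The arguments are standard in coding theory, and we include them for completeness.

\begin{lemma}\label{lem:spec}
Let $L_s$ be an $h\times n$ matrix with row space $U_s$. The eigenvalues of the Cayley hypergraph of $(U_s)_{s\in S}$ are
\[
\lambda_x=dk\Big(\PP(L_sx=0)-\frac1k\Big),\qquad x\in\F^n,
\]
where $x=0$ gives the trivial eigenvalue $d(k-1)$.
\end{lemma}

\begin{proof}
We have $(Af)(v)=\sum_s\sum_{u\in U_s\setminus\{0\}}f(v+u)$, so the characters $\chi_x(v)=\exp(2\pi i\langle x,v\rangle/p)$ form a basis of eigenvectors. The sum of $\chi_x$ over $U_s\setminus\{0\}$ equals $k-1$ if $L_sx=0$, and equals $-1$ otherwise.
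\end{proof}

\begin{theorem}[lower bound on the degree]\label{thm:lower}
Let $0<\eps\le1/4$, $N>k$ and $N\ge\eps^{-2}$. Every Cayley hypergraph with $\lambda\le\eps d(k-1)$ satisfies
\[
d\ge c\,\frac{\Delta(k,\eps)\log_kN}{\log(1/\eps)},
\]
where $c>0$ is an absolute constant.
\end{theorem}

\begin{proof}
Suppose first that $\eps\ge1/k$, so that $\Delta(k,\eps)\le2/\eps$. Let $j=\lceil n/h\rceil-1\ge n/(2h)$. Any $j$ of the maps $L_s$ have a common nonzero vector in their kernels. By Lemma \ref{lem:spec}, we get $d>j$ and $kj-d\le\eps dk$. Hence $d\ge j/(2\eps)$, as required.

Now suppose that $\eps<1/k$, so that $\Delta(k,\eps)\le2/(k\eps^2)$. Let $D=d(k-1)$ and $t=\lfloor\log N/(2\log(1/\eps))\rfloor\ge1$. Let $\mu$ be the distribution after $t$ steps of the walk with transition matrix $A/D$, started at $0$. Since the group is abelian, the support of $\mu$ has at most $\binom{D+t}{t}$ points. The Cauchy--Schwarz inequality and Parseval's identity give
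\[
\Big(\frac{t}{e(D+t)}\Big)^t\le\sum_v\mu(v)^2=\frac1N\sum_x\Big(\frac{\lambda_x}{D}\Big)^{2t}\le\frac1N+\eps^{2t}\le2\eps^{2t}.
\]
Therefore $dk\ge D\ge t/(10\eps^2)$, and the claim follows.
\end{proof}

\section{Spectral gap of explicit regular hypergraphs}\label{sec:gap}

Our main result matches Theorem \ref{thm:lower} up to the factor $\Lambda(\eps)$.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/4$, $k=p^h$ and $N=p^n\ge4k/\eps$. There is a $(d,k)$-regular Cayley hypergraph on $\F^n$ with
\[
\lambda\le\eps d(k-1)\qquad\text{and}\qquad d\le\Lambda(\eps)\,\Delta(k,\eps)\log_kN.
\]
Bases of its $d$ subspaces can be computed deterministically in time polynomial in $n$ and $1/\eps$.
\end{theorem}

\begin{remark}
By \cite[Theorems 3.3 and 3.5(1)]{DZ}, every vertex set $W$ of this hypergraph has at least $|W|/(\eps^2+|W|/N)$ neighbors, and the simple random walk has mixing rate at most $\eps$.
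\end{remark}

\begin{remark}
For $k=2$, a bound of the form $n\eps^{-2-o(1)}$ is the theorem of Ta-Shma \cite{TS}. Our error term is smaller than the one in \cite{TS}, but that term has since been improved in \cite{CC}, and we claim no further improvement for $k=2$. The new statement is the nearly optimal dependence on $k$. We do not know how to remove the factor $\Lambda(\eps)$, or how to make the constants independent of $p$.
\end{remark}

We will deduce Theorem \ref{thm:main} from the following result.

\begin{theorem}\label{thm:hash}
For all $n,h\ge1$ and $0<\eps\le1/4$, there is an $\eps$-uniform family of linear maps $L_s:\F^n\to\F^h$, indexed by a set $S$ consisting of all strings of digits of some length, with
\[
|S|\le\Lambda(\eps)\,\Delta(k,\eps)\,\lceil n/h\rceil.
\]
Given $s$ and $x$, one can compute $L_sx$ deterministically in time polynomial in $n$, $h$ and $\log(1/\eps)$.
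\end{theorem}

The proof has three steps. The first gives fingerprints whose seed has nearly optimal length but whose output is too long. Codes with parameters of this kind are known, from algebraic geometry \cite{TVZ} and from dispersers \cite{Gur}. We give a direct proof that covers every $n$. It combines the distance amplification of \cite{ABNNR,AEL} with the expander walks of \cite{AKS}.

\begin{lemma}[fingerprints]\label{lem:finger}
There is an integer constant $C_0$ with the following property. For all integers $n,t\ge1$ there is a linear map $f:\F^n\to\F^{C_0t^2}$, depending on a seed of $\sigma$ digits with $p^\sigma\le C_0ntp^t$, such that
\[
\PP(f(x)=0)\le p^{-t}\qquad\text{for all }x\ne0.
\]
It can be evaluated in time polynomial in $n$ and $t$.
\end{lemma}

\begin{proof}
Let $E$, $n'$ and $\delta$ be as in Lemma \ref{lem:jus}, and put $\theta=1-(8-5\sqrt2)/p^3$. Choose an integer $r=O(t)$ with
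\[
\big(1-(1-\theta)\delta/p^2\big)^r\le p^{-t}/2,
\]
and let $B=p^{3r}$.

If $n'\le B$, let $Q$ be the least power of $p$ with $Q\ge n'p^t$. Regard $Ex$ as the coefficient list of a polynomial of degree less than $n'$, and let $f(x)$ be its value at a uniformly random point of $\F_Q$. This map has all the required properties, and its output has $O(t)$ digits.

Now assume $n'>B$. Let $M$ be the least power of $p^2$ with $MB\ge n'$, so that $MB\le p^2n'$. Pad $Ex$ with zeros and cut it into $M$ blocks of $B$ digits. Regard block $\beta$ as a polynomial $g_\beta$ of degree less than $B$. If $x\ne0$, then at least $\delta n'/B\ge\delta M/p^2$ of these polynomials are nonzero.

Since $M$ is a square, Lemma \ref{lem:gg} gives eight permutations of the blocks. Add $p^3-8$ copies of the identity, and label the resulting permutations by $\F^3$. The average $P$ of their matrices is symmetric and has second eigenvalue at most $\theta$.

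Let $Q$ be the least power of $p$ with $Q\ge2(r+1)Bp^t$. The seed consists of a block $\beta_0$ and an element $\alpha\in\F_Q$. As $Q\ge p^{3r}$, we can read the first $3r$ digits of $\alpha$ as $r$ labels. They define a walk $\beta_0,\beta_1,\dots,\beta_r$ with transition matrix $P$. Set
\[
f(x)=\big(g_{\beta_0}(\alpha),\dots,g_{\beta_r}(\alpha)\big).
\]
This is linear in $x$ and has $(r+1)\log_pQ=O(t^2)$ digits. The number of seeds is $MQ\le2p^3(r+1)n'p^t=O(ntp^t)$.

Fix $x\ne0$ and let $Z=\{\beta:g_\beta=0\}$. If $f(x)=0$, then either the walk stays in $Z$, or there is an $i$ with $\beta_i\notin Z$ and $g_{\beta_i}(\alpha)=0$.

For the first event, note that $P\preceq\theta I+(1-\theta)\mathbf 1\mathbf 1^\top/M$. The principal submatrix $P_Z$ is symmetric with nonnegative entries, so its norm is its largest eigenvalue. Hence
\[
\|P_Z\|\le\theta+(1-\theta)|Z|/M\le1-(1-\theta)\delta/p^2.
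\]
The walk stays in $Z$ with probability $M^{-1}\mathbf 1^\top P_Z^r\mathbf 1\le p^{-t}/2$.

For the second event, observe that for each fixed $\alpha$ the map $\beta_0\mapsto\beta_i$ is a permutation. Thus $\beta_i$ and $\alpha$ are independent. A nonzero $g_\beta$ has fewer than $B$ roots, so a union bound over $i$ gives probability at most $(r+1)B/Q\le p^{-t}/2$.
\end{proof}

The next lemma is the main step. It shortens the output while adding almost nothing to the seed. It also produces the output one digit at a time as the seed is read, which we will need afterwards.

\begin{lemma}[cumulative hashing]\label{lem:chain}
There is a constant $C_1>0$ such that the following holds with $K_b=\exp(C_1\sqrt{b\log b})$. For all integers $n\ge1$ and $b\ge2$, there are an integer $\ell$ with $p^\ell\le nK_b$ and a linear map $z=(z_1,\dots,z_b):\F^n\to\F^b$, depending on a seed of $\ell+b$ digits, with these properties:
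\begin{enumerate}
\item The linear form $z_i$ depends only on the first $\ell+i$ digits of the seed.
\item For all $x\ne0$, $1\le i\le b$ and $y\in\F^i$,
\[
\PP\big((z_1(x),\dots,z_i(x))=y\big)\le K_b\,p^{-i}.
\]
\end{enumerate}
The map $z$ can be evaluated in time polynomial in $n$ and $b$.
\end{lemma}

\begin{proof}
Put
\[
w=\big\lceil\sqrt{b\log b}\,\big\rceil,\qquad q=p^w,\qquad T=\lceil b/w\rceil,\qquad m=C_0b^3.
\]
Let $\ell_0$ be the least integer with $p^{\ell_0}\ge C_0nb$, and let $\ell=\ell_0+w$. Write the first $\ell_0+Tw$ digits of the seed as
\[
(s_0,s_1,\dots,s_T),\qquad s_0\in\F^{\ell_0},\quad s_1,\dots,s_T\in\F_q.
\]

For $1\le j<T$, apply Lemma \ref{lem:finger} with $t=jw<b$. The resulting map $f_j$ needs at most $\ell_0+jw$ digits, and we take them from the beginning of our seed. Thus $f_j$ depends only on $s_0,\dots,s_j$, and
\begin{equation}\label{eq:fj}
\PP(f_j(x)=0)\le q^{-j}\qquad\text{for all }x\ne0.
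\end{equation}
The maps $f_j$ need not be independent of each other.

For $1\le j\le T$, let $c_{j,1}(x),\dots,c_{j,m}(x)$ be the list of all digits of $f_1(x),\dots,f_{j-1}(x)$, padded with zeros. Define
\begin{equation}\label{eq:oj}
o_j(x)=\sum_{\nu=1}^m c_{j,\nu}(x)\,s_j^{\nu}\in\F_q.
\end{equation}
Let $z(x)$ consist of the first $b$ digits of $(o_1(x),\dots,o_T(x))$. This is linear in $x$. The form $z_i$ belongs to $o_{\lceil i/w\rceil}$, so it depends only on the first $\ell_0+w\lceil i/w\rceil\le\ell+i$ digits of the seed. This proves (1).

To prove (2), fix $x\ne0$, an index $1\le J\le T$, and values $y_1,\dots,y_J\in\F_q$. Let $\tau$ be the least $j\in\{1,\dots,J-1\}$ with $f_j(x)\ne0$, and let $\tau=J$ if there is no such $j$. The event $\{\tau=j\}$ is determined by $s_0,\dots,s_j$. For $j\ge2$ it implies $f_{j-1}(x)=0$. By \eqref{eq:fj}, and trivially for $j=1$,
\begin{equation}\label{eq:tau}
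\PP(\tau=j)\le q^{1-j},\qquad1\le j\le J.
\end{equation}

Let $j<j'\le J$, and condition on any values of $s_0,\dots,s_{j'-1}$ for which $\tau=j$. The coefficients $c_{j',\nu}(x)$ are then fixed. They are not all zero, because they include the digits of $f_j(x)$. So $o_{j'}(x)-y_{j'}$ is a nonconstant polynomial of degree at most $m$, evaluated at the uniformly random point $s_{j'}$. It vanishes with conditional probability at most $m/q$. Applying this for $j'=j+1,\dots,J$ in turn and using \eqref{eq:tau}, we obtain
\[
\PP\big(o_1(x)=y_1,\dots,o_J(x)=y_J\big)\le\sum_{j=1}^Jq^{1-j}\Big(\frac mq\Big)^{J-j}\le Tm^Tq^{1-J}.
\]
The final bound also holds trivially for $J=0$.

The first $i$ digits of $z(x)$ determine $o_1(x),\dots,o_J(x)$ for $J=\lfloor i/w\rfloor$, and $q^{-J}\le qp^{-i}$. So the probability in (2) is at most $Tm^Tq^2p^{-i}$. Finally,
\[
\log(Tm^Tq^2)=O(T\log b+w)=O\big(\sqrt{b\log b}\big)
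\]
and $p^\ell\le pC_0nbq$. The lemma follows if $C_1$ is large enough.
\end{proof}

Lemma \ref{lem:chain} only bounds probabilities from above, and only up to the factor $K_b$. The last step turns this into a precise two-sided estimate. For $p=2$ and $h=1$, it is the familiar concatenation with a Hadamard code, as in \cite{AGHP}. For large $h$ we cannot afford to draw all the multipliers below independently of $z$. Property (1) allows us to take all but the last of them from the seed of $z$ itself.

\begin{lemma}\label{lem:precise}
Let $1\le h<b$, and let $\ell$ and $K_b$ be as in Lemma \ref{lem:chain}. There is a $(K_bp^{-b})$-uniform family of linear maps $\F^n\to\F^h$ with a seed of $\ell+2b-h$ digits. It can be evaluated in time polynomial in $n$ and $b$.
\end{lemma}

\begin{proof}
Put $g=b-h$, and write $h=h_1+(r-1)g$ with $1\le h_1\le g$ and $r\ge1$. Then $\ell+2b-h=\ell+h_1+(r+1)g$, so we can write the seed as
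\[
(a_0,a_1,\dots,a_r),\qquad a_0\in\F^{\ell+h_1+g},\quad a_1,\dots,a_r\in\F_{p^g}.
\]
Let $z$ be the map of Lemma \ref{lem:chain}, computed from the first $\ell+b$ digits of this seed. Cut its output into consecutive pieces,
\[
z(x)=(u,v_1,\dots,v_r),\qquad v_1\in\F^{h_1},\quad u,v_2,\dots,v_r\in\F_{p^g}.
\]
The pieces $u,v_1,\dots,v_i$ are the first $h_1+ig$ digits of $z(x)$. By Lemma \ref{lem:chain}(1), for fixed $x$ they are determined by the first $\ell+h_1+ig$ digits of the seed, that is, by $a_0,\dots,a_{i-1}$.

Let $\pi:\F_{p^g}\to\F^{h_1}$ keep the first $h_1$ digits, and define the linear map
\[
Lx=\big(\pi(a_1u)+v_1,\ a_2u+v_2,\ \dots,\ a_ru+v_r\big)\in\F^h.
\]

Fix $x\ne0$ and $y\in\F^h$. The event $\{u\ne0\}$ is determined by $a_0$. On this event, the $i$-th component of $Lx$ is exactly uniform given $a_0,\dots,a_{i-1}$, and the earlier components are determined by these variables. Hence $\PP(Lx=y,\ u\ne0)=\PP(u\ne0)/k$. When $u=0$ we have $Lx=(v_1,\dots,v_r)$. Therefore
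\[
\PP(Lx=y)-\frac1k=\PP\big(z(x)=(0,y)\big)-\frac{\PP(u=0)}k.
\]
By Lemma \ref{lem:chain}(2), with $i=b$ and with $i=g$, the right side is a difference of two numbers in $[0,K_bp^{-b}]$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:hash}]
Let $b\ge2$ be the least integer with $K_bp^{-b}\le\eps$. Then $b=O(\log(1/\eps))$, so $K_b\le\Lambda(\eps)$. By minimality, $p^b\le p^2K_b/\eps$.

If $h<b$, take the family in Lemma \ref{lem:precise}. It is $\eps$-uniform. Since $n\le b\lceil n/h\rceil$, its size is
\[
p^{\ell+2b-h}\le\frac{p^4K_b^3\,n}{k\eps^2}\le\frac{\Lambda(\eps)}{k\eps^2}\lceil n/h\rceil.
\]

If $h\ge b$, let $r=\lfloor h/b\rfloor$. After padding with zeros, cut $x$ into $r$ pieces $x_1,\dots,x_r$ of length $\lceil n/r\rceil\le2b\lceil n/h\rceil$. Apply the map $z$ of Lemma \ref{lem:chain} to every piece with the same seed, and put
\[
Lx=\big(z(x_1),\dots,z(x_r),0,\dots,0\big)\in\F^h.
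\]
If $x\ne0$, then some piece is nonzero, so $\PP(Lx=y)\le K_bp^{-b}\le\eps$ for every $y$. Also $1/k\le p^{-b}\le\eps$, so the family is $\eps$-uniform. Its size is at most
\[
2b\lceil n/h\rceil K_bp^b\le\frac{\Lambda(\eps)}{\eps}\lceil n/h\rceil.
\]
In both cases the running time follows from the lemmas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:spec} and the inequality $k\le2(k-1)$, it suffices to find a family of the stated size of \emph{surjective} linear maps $L'_s:\F^n\to\F^h$ such that
\begin{equation}\label{eq:goal}
\Big|\PP(L'_sx=0)-\frac1k\Big|\le\frac\eps2\qquad\text{for all }x\ne0.
\end{equation}
We then take $U_s$ to be the row space of $L'_s$. Note that $n>h$, so $\lceil n/h\rceil\le2\log_kN$.

Suppose that $k\ge2/\eps$. Take an $(\eps/2)$-uniform family $L_s:\F^{n-h}\to\F^h$ from Theorem \ref{thm:hash}. For $x=(x',x'')\in\F^h\times\F^{n-h}$, put $L'_sx=x'+L_sx''$. These maps are surjective. If $x''\ne0$, then \eqref{eq:goal} follows from uniformity. If $x''=0$ and $x'\ne0$, the probability is zero, and \eqref{eq:goal} holds because $1/k\le\eps/2$.

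Suppose that $k<2/\eps$. Take an $(\eps/4)$-uniform family $L_s:\F^n\to\F^h$ from Theorem \ref{thm:hash}. Let $n_0$ be the least integer with $p^{n_0}\ge4k/\eps$. Then $h\le n_0\le n$ and $p^{n_0}\le8p/\eps^2$. For $c\in\F_{p^{n_0}}$, let $R_cx$ be the first $h$ digits of the field product $c\cdot(x_1,\dots,x_{n_0})$. For each fixed $c$, the family $(L_s+R_c)_{s\in S}$ is still $(\eps/4)$-uniform.

For a nonzero row vector $\xi\in\F^h$, the linear map $c\mapsto\xi R_c$ is injective, since $R_c$ is surjective for $c\ne0$. So for each $s$ and $\xi$ there is at most one $c$ with $\xi(L_s+R_c)=0$. Thus for each $s$, fewer than $k$ values of $c$ make $L_s+R_c$ fail to be surjective. By averaging, there is a $c$ for which the proportion of such $s$ is at most $kp^{-n_0}\le\eps/4$. We find it by trying all values of $c$.

Let $L'_s=L_s+R_c$ when this map is surjective, and let $L'_s$ be the projection onto the first $h$ coordinates otherwise. The replacement changes each probability by at most $\eps/4$, so \eqref{eq:goal} holds. All steps take time polynomial in $n$ and $1/\eps$.
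\end{proof}

\section{Codes, hash functions and cover-free hypergraphs}\label{sec:codes}

We finish with three consequences of Theorem \ref{thm:hash}. A code of length $d$ with $p^n$ words over an alphabet of size $k=p^h$ has \emph{rate} $n/(hd)$. The \emph{relative distance} between two words is the proportion of coordinates in which they differ.

\begin{theorem}\label{thm:codes}
Let $k=p^h$, $n\ge h$ and $0<\eps\le1/4$. There is an $\F$-linear code with $p^n$ words over the alphabet $\F^h$ whose rate is at least
\[
\frac{\min\{\eps,k\eps^2\}}{\Lambda(\eps)},
\]
and in which any two distinct words have relative distance within $\eps$ of $1-1/k$. It can be encoded in time polynomial in $n$ and $1/\eps$.

In particular, there are explicit codes with relative distance at least $1-\eps$, alphabet size less than $4/\eps$, and rate $\eps^{1+o(1)}$.
\end{theorem}

\begin{proof}
Encode $x$ as $(L_sx)_{s\in S}$, using the family in Theorem \ref{thm:hash}. The words for $x$ and $x'$ agree in coordinate $s$ exactly when $L_s(x-x')=0$. This gives the bound on the distance, and the bound on $|S|$ gives the rate. For the last statement, take $p=2$, let $k$ be the least power of $2$ with $k\ge2/\eps$, and apply the first part with $\eps/2$.
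\end{proof}

By Lemma \ref{lem:spec}, Theorem \ref{thm:lower} is the corresponding upper bound on the rate for the codes that come from Cayley hypergraphs. For comparison, rate $\Omega(\eps)$ at relative distance $1-\eps$ is obtained with alphabet size $2^{O(1/\eps)}$ in \cite{ABNNR}, and with alphabet size $O(\eps^{-2})$ by algebraic geometry codes \cite{TVZ}.

Next we consider the one-time authentication of Wegman and Carter \cite{WC}. A sender and a receiver share a random key. An adversary sees one message with its tag, and tries to produce the tag of a different message. For $n$-bit messages and forgery probability about $2^{-h}$, keys of about $\log_2n+2h$ bits are known to exist \cite{GN}. The explicit constructions that we know of use about $2\log_2n+2h$ bits or $\log_2n+3h$ bits, or a tradeoff between the two; see \cite{BJKS}.

\begin{theorem}\label{thm:mac}
Let $n\ge1$, $h\ge2$ and $0<\eta\le1/2$, and put $b=h+\log_2(1/\eta)$. There is a family of linear maps $L_s:\F_2^n\to\F_2^h$, computable in time polynomial in $n$ and $b$, with a key $s$ of at most
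\[
\log_2n+h+2\log_2(1/\eta)+O\big(\sqrt{b\log b}\big)
\]
bits, such that $|2^h\,\PP(L_sx=y)-1|\le\eta$ for all $x\ne0$ and all $y$.

Consequently, $n$-bit messages can be authenticated with $h$-bit tags, forgery probability at most $2^{1-h}$, and a key of $\log_2n+2h+O(\sqrt{h\log h})$ bits.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:hash} with $p=2$ and $\eps=\eta2^{-h}$, and note that $\Delta(k,\eps)\le2^{h+1}\eta^{-2}$. For authentication, take $\eta=1/2$ and let the tag of $x$ be $L_sx+v$, where $v\in\F_2^h$ is a further uniformly random part of the key. Given one message and its tag, $s$ is still uniform. To forge the tag of $x'\ne x$ one must guess $L_s(x'-x)$, and any guess is correct with probability at most $(1+\eta)2^{-h}$.
\end{proof}

Finally, a hypergraph is \emph{$t$-cover-free} if no hyperedge is contained in the union of $t$ others. These hypergraphs are the designs used in group testing. With $2^n$ hyperedges and $n$ large, they need $\Omega(nt^2/\log t)$ vertices \cite{DR}. Porat and Rothschild \cite{PR} construct them with $O(nt^2)$ vertices in time polynomial in $2^n$. The construction of Kautz and Singleton \cite{KS} computes each hyperedge in time polynomial in $n$ and $t$, but uses about $n^2t^2$ vertices.

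\begin{theorem}\label{thm:cover}
For all $n,t\ge1$ there is a uniform hypergraph with $2^n$ hyperedges on at most $nt^2\Lambda(1/(4t))$ vertices, in which at least half of each hyperedge lies outside the union of any $t$ others. Each hyperedge can be computed from its index in time polynomial in $n$ and $t$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:hash} with $p=2$, $\eps=1/(4t)$, and $k$ the least power of $2$ with $k\ge4t$. On the vertex set $S\times\F_2^h$, take the hyperedges $\{(s,L_sx):s\in S\}$ for $x\in\F_2^n$. Each has $|S|$ vertices, and any two of them share at most $(1/k+\eps)|S|\le|S|/(2t)$ vertices. The number of vertices is $k|S|\le nt^2\Lambda(\eps)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi. Deterministic simulation in LOGSPACE. In \emph{STOC}, 1987.

\bibitem{ABNNR} N. Alon, J. Bruck,  J. Naor, M. Naor and R. M. Roth. Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs. \emph{IEEE Trans. Inform. Theory} 38, 1992.

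\bibitem{AEL} N. Alon, J. Edmonds and M. Luby. Linear time erasure codes with nearly optimal recovery. In \emph{FOCS}, 1995.

\bibitem{AGHP} N. Alon, O. Goldreich, J. H\aa stad and R. Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures Algorithms} 3, 1992.

\bibitem{AR} N. Alon and Y. Roichman. Random Cayley graphs and expanders. \emph{Random Structures Algorithms} 5, 1994.

\bibitem{BT} A. Ben-Aroya and A. Ta-Shma. Constructing small-bias sets from algebraic-geometric codes. \emph{Theory Comput.} 9, 2013.

\bibitem{BJKS} J. Bierbrauer, T. Johansson, G. Kabatianskii and B. Smeets. On families of hash functions via geometric codes and concatenation. In \emph{CRYPTO}, 1993.

\bibitem{BD} G. Blanc and D. Doron. New near-linear time decodable codes closer to the GV bound. In \emph{CCC}, 2022.

\bibitem{BDH} G. Brito, I. Dumitriu and K. D. Harris. Spectral gap in random bipartite biregular graphs and applications. \emph{Combin. Probab. Comput.} 31, 2022.

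\bibitem{CC} G. Cohen and I. Cohen. Wide replacement products meet Gray codes: toward optimal small-bias sets. Preprint, ECCC, 2025.

\bibitem{DZ} I. Dumitriu and Y. Zhu. Spectra of random regular hypergraphs. \emph{Electron. J. Combin.} 28, 2021. arXiv:1905.06487; theorem numbers refer to the arXiv version.

\bibitem{DR} A. G. D'yachkov and V. V. Rykov. Bounds on the length of disjunctive codes. \emph{Problemy Peredachi Informatsii} 18, 1982.

\bibitem{FL} K. Feng and W.-C. W. Li. Spectra of hypergraphs and applications. \emph{J. Number Theory} 60, 1996.

\bibitem{Fri} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem{FW} J. Friedman and A. Wigderson. On the second eigenvalue of hypergraphs. \emph{Combinatorica} 15, 1995.

\bibitem{GG} O. Gabber and Z. Galil. Explicit constructions of linear-sized superconcentrators. \emph{J. Comput. System Sci.} 22, 1981.

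\bibitem{GN} P. Gemmell and M. Naor. Codes for interactive authentication. In \emph{CRYPTO}, 1993.

\bibitem{Gur} V. Guruswami. Better extractors for better codes? In \emph{STOC}, 2004.

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43, 2006.

\bibitem{HMZ} J.-T. Hsieh, S. Mohanty and R. Y. Zhang. Explicit almost-optimal $\eps$-balanced codes via free expander walks. Preprint, 2026.

\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.

\bibitem{JM} A. Jalan and D. Moshkovitz. Near-optimal Cayley expanders for abelian groups. In \emph{FSTTCS}, 2021.

\bibitem{JMRW} F. G. Jeronimo, T. Mittal, S. Roy and A. Wigderson. Almost Ramanujan expanders from arbitrary expanders via operator amplification. In \emph{FOCS}, 2022.

\bibitem{Jus} J. Justesen. A class of constructive asymptotically good algebraic codes. \emph{IEEE Trans. Inform. Theory} 18, 1972.

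\bibitem{KS} W. H. Kautz and R. C. Singleton. Nonrandom binary superimposed codes. \emph{IEEE Trans. Inform. Theory} 10, 1964.

\bibitem{LS} W.-C. W. Li and P. Sol\'e. Spectra of regular graphs and hypergraphs and orthogonal polynomials. \emph{European J. Combin.} 17, 1996.

\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.

\bibitem{LP} K. Lucca and L. Pesenti. Norm bounds for sparse random tensors and spectral gap of random hypergraphs. arXiv:2607.07308.

\bibitem{NN} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.

\bibitem{OW} R. O'Donnell and X. Wu. Explicit near-fully X-Ramanujan graphs. In \emph{FOCS}, 2020.

\bibitem{OAI} OpenAI. Deterministic nonbipartite Ramanujan graphs in every fixed degree. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{PR} E. Porat and A. Rothschild. Explicit nonadaptive combinatorial group testing schemes. \emph{IEEE Trans. Inform. Theory} 57, 2011.

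\bibitem{Sho} V. Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Math. Comp.} 54, 1990.

\bibitem{TS} A. Ta-Shma. Explicit, almost optimal, epsilon-balanced codes. In \emph{STOC}, 2017.

\bibitem{TVZ} M. A. Tsfasman, S. G. Vl\u{a}du\c{t} and T. Zink. Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound. \emph{Math. Nachr.} 109, 1982.

\bibitem{WC} M. N. Wegman and J. L. Carter. New hash functions and their use in authentication and set equality. \emph{J. Comput. System Sci.} 22, 1981.

\bibitem{ZZ} Z. Zhou and Y. Zhu. Sharp spectral norm concentration and regularization of sparse random tensors. arXiv:2609.20520.

\end{thebibliography}

\end{document}
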